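\documentclass[11pt]{amsart}
\usepackage{fullpage, amsmath, amssymb}

\title{Endpoints of singular paths of distributions of rank two and of corank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bR}{\mathbf{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\Abn}{\operatorname{Abn}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\begin{abstract}
  We show that the Sard conjecture of sub-Riemannian geometry fails
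  for an explicit polynomial distribution of rank two on $\bR^4$.
  Both the rank and the dimension are the least possible. We also
  disprove the minimal rank Sard conjecture of Belotto da Silva,
  Parusi\'nski, and Rifford: there is a polynomial distribution of
  corank one on $\bR^7$ for which any two points are joined by a
  singular path of minimal rank. Adding a smooth example in dimension
  five, we find that the Sard conjecture holds for all smooth
  distributions of rank $m$ in dimension $n>m$ exactly when $(m,n)$ is
  $(2,3)$ or $(3,4)$. In all the examples the singular paths branch,
  and an open set is steered to one point by infinitely many choices
  made within finite length.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Singular paths of distributions}
Let $M$ be a smooth connected manifold of dimension $n$, and let
$\Delta \subset TM$ be a smooth subbundle of rank $m$, with
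$2 \leq m < n$. We call $\Delta$ a \emph{distribution} if it is bracket
generating, i.e., if the iterated Lie brackets of its sections span $TM$
at every point. In our examples $M=\bR^n$, and $\Delta$ has a global
frame $X_1, \ldots, X_m$. We recall the definitions in this setting;
see \cite{Mon,Rif} for the general case. We say that $\Delta$ is
\emph{polynomial} if the $X_i$ can be chosen with polynomial
coefficients.

A \emph{horizontal path} from $o \in M$ is a solution
$\gamma: [0,1] \to M$ of
\[
\dot\gamma = \sum_{i=1}^m u_i X_i(\gamma), \qquad \gamma(0)=o,
\qquad u \in L^2([0,1],\bR^m).
\]
Its \emph{rank} is the rank of the differential at $u$ of the endpoint
map $u \mapsto \gamma(1)$. This lies between $m$ and $n$. The path is
\emph{singular} if its rank is less than $n$, and of \emph{minimal
rank} if its rank is $m$. Our objects of study are the sets
\[
\Abn^{\min}(o) \subseteq \Abn(o) \subseteq M
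\]
of endpoints of paths from $o$ which are, respectively, of minimal rank
and singular. If $\Delta$ has corank one, i.e., $m=n-1$, these two sets
are equal.

The \emph{Sard conjecture} asserts that $\Abn(o)$ always has Lebesgue
measure zero; see \cite[\S 10.2]{Mon} and \cite{Agr}. Sard's theorem
does not apply, because the domain of the endpoint map has infinite
dimension (cf.~\cite{Kup}). The conjecture holds for $(m,n)=(2,3)$,
where nonconstant singular paths lie in the Martinet set \cite{ZZ,BR},
and much more is known there in the analytic case \cite{BFPR}. It also
holds for all smooth distributions with $(m,n)=(3,4)$ and for generic
distributions of corank one \cite{BPR2}, and for several classes of
Carnot groups \cite{LMOPV,BV}.

The first of our results treats every corank greater than one.
\begin{theorem}\label{t:main1}
  For $2 \leq m \leq n-2$, there is a polynomial distribution of rank
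  $m$ on $\bR^n$ such that $\Abn(0)$ has nonempty interior. For
  $(m,n)=(2,4)$ one can take the distribution spanned by
\begin{equation}\label{e:example}
X_1 = \partial_v, \qquad
X_2 = \partial_x + (x^4+3v^2)\,\partial_y
 + (2x^{12}v^3 + x^{12}y - y^3)\,\partial_z.
\end{equation}
\end{theorem}

Belotto da Silva, Parusi\'nski, and Rifford \cite{BPR1} singled out a
weaker assertion, the \emph{minimal rank Sard conjecture}: the set
$\Abn^{\min}(o)$ has measure zero. They proved it for analytic
distributions whose associated foliations satisfy a condition called
splittability, and in particular for analytic distributions of rank
three. The next theorem shows that it is false in general.
\begin{theorem}\label{t:main2}
  For $n \geq 7$, there is a polynomial distribution of corank one on
  $\bR^n$ such that $\Abn^{\min}(o) = \bR^n$ for every $o \in \bR^n$.
\end{theorem}
Smooth examples exist in two further dimensions.
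\begin{theorem}\label{t:main3}
  For $n \geq 5$, there is a smooth distribution $\Delta$ of corank one
  on $\bR^n$ such that $\Delta+[\Delta,\Delta]=T\bR^n$ and
  $\Abn^{\min}(0)$ has nonempty interior.
\end{theorem}
Theorems \ref{t:main1} and \ref{t:main3} cover all pairs $(m,n)$ except
$(2,3)$ and $(3,4)$. With the positive results quoted above, this gives
\begin{corollary}\label{c:class}
  Let $2 \leq m < n$. The Sard conjecture holds for all smooth
  distributions of rank $m$ on manifolds of dimension $n$ if and only
  if $(m,n)$ is $(2,3)$ or $(3,4)$.
\end{corollary}
We make no assertion about length-minimizing singular paths, or about
Carnot groups.

\subsection{Aims and plan of the paper}
Singular paths are projections of characteristics of a closed two-form,
and the flow along characteristics preserves a transverse volume. The
results of \cite{BPR1,BPR2} rest on this incompressibility: a set of
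positive transverse volume cannot be carried injectively into a very
small neighborhood of a point. Our aim is to produce characteristics
which branch so often that the transport is far from injective. In
\S \ref{s:gen} we set up the language for this.

In \S \ref{s:two} we prove Theorem \ref{t:main1}. The distribution
\eqref{e:example} has two families of characteristics, and a path can
pass from one to the other along a hypersurface. Alternating between
them gives two return maps close to the identity. We choose between
these maps by a feedback rule which keeps the path in a cusp with tip
at the origin.

In \S \ref{s:one} we prove Theorem \ref{t:main2}. There the
characteristics fill out the solution curves of a complex Fuchsian
system, and the choices come from its monodromy. Finally, in
\S \ref{s:smooth} we prove Theorem \ref{t:main3}, where the choices are
binary digits.

\section{General theory}\label{s:gen}
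Throughout, $\Delta$ is a distribution on $\bR^n$ with frame
$X_1,\ldots,X_m$. Lengths are Euclidean, and a variable used as a
subscript denotes a partial derivative.

\subsection{Reformulation in terms of characteristic paths}
We use the standard criterion for singularity
\cite[Proposition 1.11]{Rif}. A horizontal path $\gamma$ with control
$u$ is singular if and only if there is an absolutely continuous path
$\psi: [0,1] \to (\bR^n)^* \setminus \{0\}$ such that
\begin{equation}\label{e:adjoint}
\psi \cdot X_i(\gamma) = 0 \ \text{ for all } i, \qquad
\dot\psi = -\sum_i u_i\, \psi \cdot DX_i(\gamma)
\ \text{ almost everywhere}.
\end{equation}
Fix smooth one-forms $\theta$ and $\mu$ annihilating $\Delta$, such that
$\theta+\pi\mu$ vanishes nowhere for each $\pi \in \bR$. We allow
$\mu=0$.
\begin{definition}
  A Lipschitz path $(\gamma,\pi)$ in $\bR^n \times \bR$ is
  \emph{characteristic} if $\gamma$ is horizontal and, almost
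  everywhere,
\begin{equation}\label{e:char}
\dot\pi\, \mu + \iota_{\dot\gamma}(d\theta + \pi\, d\mu) = 0.
\end{equation}
  We write $P \sim Q$ if the points $P, Q \in \bR^n\times\bR$ are joined
  by a characteristic path.
\end{definition}
These conditions are linear in the velocity. Hence characteristic paths
can be reversed and concatenated, and $\sim$ is an equivalence relation.
\begin{proposition}\label{p:sing}
  If $(\gamma,\pi)$ is characteristic, then $\gamma$ is singular.
\end{proposition}
\begin{proof}
  Put $\vartheta = \theta+\pi\mu$, and let $\psi$ be its value along the
  path. Then $\psi$ is Lipschitz, nowhere zero, and annihilates
  $\Delta$. Below we sum over repeated indices and take spatial
  derivatives at fixed $\pi$. By \eqref{e:char},
\[
\dot\psi_a = \dot\pi\mu_a + \dot\gamma^b\partial_b\vartheta_a
= \dot\gamma^b \partial_a\vartheta_b
= u_i X_i^b\,\partial_a \vartheta_b.
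\]
  Since $\vartheta_b X_i^b$ vanishes identically, the last expression is
  $-u_i\psi_b\,\partial_a X_i^b$. This is \eqref{e:adjoint}.
\end{proof}
\begin{lemma}\label{l:concat}
  Let $c_0,c_1,\ldots$ be characteristic paths, each a finite
  concatenation of immersed $C^1$ arcs, with $c_N$ running from $P_N$ to
  $P_{N+1}$. If the sum of their lengths is finite and $P_N \to P$, then
  $P_0 \sim P$.
\end{lemma}
\begin{proof}
  Parametrize the concatenation on $[0,1)$ with constant speed, and send
  $1$ to $P$. The resulting path is Lipschitz. It satisfies the required
  conditions outside a countable set of times.
\end{proof}
\begin{remark}\label{r:product}
  Consider the distribution $\Delta \oplus T\bR^k$ on
  $\bR^n \times \bR^k$, with the pullbacks of $\theta$ and $\mu$. A
  characteristic path for $\Delta$, paired with any Lipschitz path in
  $\bR^k$, is characteristic. All our singular paths will come from
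  characteristic paths. It therefore suffices to prove Theorem
  \ref{t:main1} for $m=2$, Theorem \ref{t:main2} for $n=7$, and Theorem
  \ref{t:main3} for $n=5$.
\end{remark}

\subsection{The corank one case}\label{ss:corank}
Let $\lambda=\sum_i \lambda_i\, dx_i$ be a one-form on $\bR^{n-1}$. On
$\bR^{n-1}\times\bR$, put $\theta = dz - \lambda$ and
$\Delta=\ker\theta$. A frame is $X_i = \partial_i + \lambda_i\partial_z$,
and
\[
[X_i,X_j] = d\lambda(\partial_i,\partial_j)\,\partial_z.
\]
Further brackets with the $X_k$ differentiate this coefficient. So
$\Delta$ is bracket generating if $d\lambda$ vanishes nowhere, and also if
$d\lambda$ is polynomial and not identically zero. Here we take $\mu=0$
and omit $\pi$. Thus a Lipschitz path $(c,z)$ is characteristic exactly
when
\begin{equation}\label{e:char1}
\iota_{\dot c}\, d\lambda = 0, \qquad \dot z = \lambda(\dot c).
\end{equation}
By Proposition \ref{p:sing}, such a path has minimal rank.
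\begin{example}\label{ex:ham}
  Let $\lambda = p\,dq - H\,dt$, where $H = H(t,s,q,p)$. Then
\[
\iota_{\dot c}\,d\lambda = (\dot p + H_q\dot t)\,dq
- (\dot q - H_p \dot t)\,dp + H_s\dot t\,ds
- (H_s\dot s + H_q\dot q + H_p\dot p)\,dt.
\]
  This vanishes if $\dot q = H_p\dot t$, $\dot p = -H_q\dot t$, and
  $H_s=0$ along $c$. In that case $\lambda(\dot c) = (pH_p-H)\dot t$. The
  same computation applies when the variables are complex and $H$ is
  holomorphic.
\end{example}

\section{Distributions of rank two}\label{s:two}
\subsection{Main result}
Let $n \geq 4$ and $r = n-3$, and use coordinates
$(x,v,y,z_0,\ldots,z_{r-1})$ on $\bR^n$. Set
\[
U = x^4+3v^2, \qquad L = 2x^{12}v^3+x^{12}y-y^3, \qquad
Z = \sum_{j=0}^{r-1} x^{2j}\partial_{z_j},
\]
and let $\Delta$ be spanned by
\[
X_1 = \partial_v, \qquad X_2 = \partial_x + U\partial_y + LZ.
\]
For $n=4$ this is \eqref{e:example}.
\begin{lemma}
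  The subbundle $\Delta$ is bracket generating.
\end{lemma}
\begin{proof}
  Let $W := \frac16 (\ad X_1)^2 X_2 = \partial_y + 2x^{12}vZ$. Then
  $[W,X_2] = L_y Z - \partial_x(2x^{12}vZ)$, where $\partial_x$ acts on
  the coefficients. Hence $(\ad W)^3X_2 = L_{yyy}Z = -6Z$. Next,
  $(\ad X_2)^i Z = \partial_x^i Z$. Since the polynomials $x^{2j}$ are
  linearly independent, these fields span
  $\langle \partial_{z_0},\ldots,\partial_{z_{r-1}}\rangle$ at every
  point. Together with $X_1$, $X_2$, and $W$, they span the tangent space.
\end{proof}
We take $\theta = L\,dx - dz_0$ and $\mu = dy - U\,dx$. By Proposition
\ref{p:sing} and Remark \ref{r:product}, Theorem \ref{t:main1} follows
from
\begin{theorem}\label{t:two}
  For every $\varepsilon>0$, there is a nonempty open subset of $\bR^n$
  each of whose points has a lift to $\bR^n\times\bR$ which is joined to
  $(0,0)$ by a characteristic path of length less than $\varepsilon$.
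\end{theorem}

\subsection{Two families of characteristics}
Put $h = \pi U - L$. At fixed $\pi$ we have
$d\theta+\pi\,d\mu = -dh\wedge dx$. A horizontal path satisfies
$\dot y = U\dot x$, so \eqref{e:char} becomes
\[
(\dot\pi - L_y\dot x)\,\mu + h_v\,(\dot x\,dv - \dot v\,dx) = 0.
\]
The point of our choice of $U$ and $L$ is that $h_v$ factors:
\[
h_v = 6v\,(\pi - x^{12}v).
\]
Consider the hypersurfaces $S_0 = \{v=0\}$ and $S_1 = \{\pi = x^{12}v\}$
in the region $x>0$ of $\bR^n\times\bR$. A Lipschitz path in
$S_0 \cup S_1$ is characteristic provided that
\begin{equation}\label{e:flow}
\dot y = U\dot x, \qquad \dot z_j = x^{2j}L\,\dot x, \qquad
\dot\pi = (x^{12}-3y^2)\,\dot x.
\end{equation}

Both hypersurfaces have $(x,y,\pi,z)$ as coordinates. Points of $S_0$ and
$S_1$ with the same coordinates coincide exactly when $\pi=0$. We rescale
by
\begin{equation}\label{e:scale}
y = x^6\eta, \qquad \pi = x^{14}\rho, \qquad z_j = x^{d_j}\zeta_j,
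\qquad d_j := 19+2j.
\end{equation}
On $S_i$, for $i \in \{0,1\}$, we then have $v = i x^2\rho$. Normalizing
the time by $\dot x = x^2$, we turn \eqref{e:flow} into the vector field
\begin{equation}\label{e:F}
F_i: \qquad
\begin{aligned}
\dot x &= x^2, & \dot\eta &= 1+3i\rho^2 - 6x\eta,\\
\dot\rho &= 1-3\eta^2-14x\rho, \qquad &
\dot\zeta_j &= x\,(2i\rho^3+\eta-\eta^3 - d_j\zeta_j).
\end{aligned}
\end{equation}
Thus, in the region $x>0$, \emph{we get a characteristic path by following
$F_0$ and $F_1$, forwards or backwards, and switching between them only on
the hyperplane $\Sigma := \{\rho = 0\}$.}

The fields $F_i$ are polynomial in $(x,\eta,\rho,\zeta)$, so they are also
defined for $x \leq 0$. We use this extension to compute their return
maps.

\subsection{The return maps}
Near the origin of $\Sigma$ we use the coordinates $(x,e,Y)$, where
\[
e = \frac{\eta^3-\eta}{20}, \qquad Y_j = \zeta_j + e.
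\]
Let $D = \diag(d_0,\ldots,d_{r-1})$, and let $c \in \bR^r$ have entries
$c_j = 20-d_j = 1-2j$. Note that the $d_j$ are distinct and the $c_j$ are
nonzero.
\begin{proposition}\label{p:return}
  There are a neighborhood $\Sigma'$ of the origin in $\Sigma$ and two
  analytic maps $R_\pm: \Sigma' \to \Sigma$ with the following properties.
\begin{itemize}
\item[(i)] Each $P \in \Sigma'$ is joined to $R_\pm(P)$ by an arc of $F_0$
  and an arc of $F_1$, taken in some order and meeting on $\Sigma$. The
  durations of these arcs are uniformly bounded, and the arcs lie in a
  fixed compact set of $(x,\eta,\rho,\zeta)$-space.
\item[(ii)] The point $(x',e',Y') = R_\pm(x,e,Y)$ satisfies, uniformly on
  $\Sigma'$,
\begin{equation}\label{e:return}
\begin{aligned}
x' &= x - x^2\,T_\pm(e) + O(x^3),\\
e' &= e - x\,A_\pm(e) + O(x^2),\\
Y' &= Y + x\,T_\pm(e)\,(DY + ec) + O(x^2).
\end{aligned}
\end{equation}
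  Here $T_\pm$ and $A_\pm$ are continuous, and $T_\pm(0) = T_0$ and
  $A_\pm(0) = \mp a$ for some constants $T_0, a > 0$.
\end{itemize}
\end{proposition}
The proof is given in \S \ref{ss:return-pf}. Both maps decrease $x$, but
they move $e$ in opposite directions. This has the following consequence.
\begin{corollary}\label{c:trap}
  There are a compact neighborhood $K$ of the origin in $(e,Y)$-space and
  a number $x_*>0$ such that $\mathcal{B} := (0,x_*]\times K$ lies in
  $\Sigma'$ and has the following property. For each point of
  $\mathcal{B}$, one of the maps $R_\pm$ sends it to a point of
  $\mathcal{B}$ with
\begin{equation}\label{e:progress}
1/x' \geq 1/x + T_0/4.
\end{equation}
\end{corollary}
\begin{proof}
  For a row vector $k$, the matrix $B = D + ck$ has characteristic
  polynomial
\[
\prod_j (s-d_j)\cdot\Bigl(1 - \sum_j \frac{k_jc_j}{s-d_j}\Bigr).
\]
  By partial fractions, this can be any monic polynomial of degree $r$.
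  Choose $k$ so that $B$ has eigenvalues $-1,\ldots,-r$. Let $\|\cdot\|$ be
  the maximum norm in an eigenbasis of $B$, scaled so that
  $\|c\| \leq 1/2$. Then $\|Y+tBY\| \leq (1-t)\|Y\|$ for
  $0 \leq t \leq 1/r$.

  Put $\sigma = e - kY$, so that $DY+ec = BY+\sigma c$. By
  \eqref{e:return},
\begin{align}
Y' &= Y + xT_\pm\,(BY+\sigma c) + O(x^2), \label{e:Y}\\
\sigma' &= \sigma - xA_\pm - xT_\pm\, k(BY+\sigma c) + O(x^2).
\label{e:sigma}
\end{align}
  Let $K = \{|\sigma|\leq\delta,\ \|Y\|\leq\delta\}$. We take $\delta>0$ so
  small that $[0,\delta]\times K\subset\Sigma'$ and, on $K$,
\[
T_0/2 \leq T_\pm \leq 2T_0, \qquad |A_\pm \pm a| \leq a/4, \qquad
|T_\pm\, k(BY+\sigma c)| \leq a/4.
\]
  With $\delta$ fixed, take $x_* \leq \delta$ small enough for the
  estimates which follow.

  For either sign, \eqref{e:return} gives $0<x'<x$ and
  \eqref{e:progress}. Also for either sign, \eqref{e:Y} gives
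\[
\|Y'\| \leq (1-xT_\pm)\,\delta + xT_\pm\,\delta/2 + O(x^2) \leq \delta.
\]
  Finally, \eqref{e:sigma} gives
\[
0 < ax/4 \leq \pm(\sigma'-\sigma) \leq 2ax \leq \delta.
\]
  We apply $R_+$ if $\sigma \leq 0$ and $R_-$ if $\sigma>0$. In both cases
  $|\sigma'|\leq\delta$.
\end{proof}
\begin{example}
  For the distribution \eqref{e:example} we have $D=19$, $c=1$, and
  $k=-20$. The choice between $R_+$ and $R_-$ is then made by the sign of
  $e+20Y$.
\end{example}

\subsection{Proof of Theorem \ref{t:two}}
Let $P_0 \in \mathcal{B}$. Corollary \ref{c:trap} gives a sequence
$P_0, P_1, \ldots$ in $\mathcal{B}$, with $P_{N+1}$ equal to $R_+(P_N)$ or
$R_-(P_N)$, whose $x$-coordinates satisfy
\[
0 < x_N \leq (x_0^{-1} + NT_0/4)^{-1}.
\]
Consider the two arcs joining $P_N$ to $P_{N+1}$. They have bounded
duration and $\dot x = x^2$. So, after decreasing $x_*$ if necessary, we
have $0 < x \leq 2x_N$ along them. In particular they define a
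characteristic path $c_N$ in $S_0 \cup S_1$, made of two immersed arcs.

By Proposition \ref{p:return}.(i), the functions $\eta,\rho,\zeta_j$ and
their time derivatives are bounded along these arcs, independently of $N$.
By \eqref{e:scale} and the formula $v = ix^2\rho$, each of
$\dot x,\dot v,\dot y,\dot z_j,\dot\pi$ is then $O(x_N^2)$. Hence
\[
\sum_{N \geq 0} \operatorname{length}(c_N)
= O\Bigl(\sum_{N\geq 0} x_N^2\Bigr) = O(x_0).
\]
Moreover, $P_N \to (0,0)$ in $\bR^n\times\bR$, again by \eqref{e:scale}.
By Lemma \ref{l:concat}, $P_0$ is joined to $(0,0)$ by a characteristic
path of length $O(x_0)$.

Thus there is a nonempty open subset $V$ of $\Sigma \cap \{x>0\}$, as close
to the origin as we wish, whose points are joined to $(0,0)$ by
characteristic paths of length less than $\varepsilon/2$. The field $F_1$
is transverse to $V$, since $\dot\rho = 1-3\eta^2 \neq 0$ there. So the arcs
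of $F_1$ of length less than $\varepsilon/2$ issuing from $V$ cover a
nonempty open subset of $S_1$. Finally, $S_1$ is the graph of the function
$\pi = x^{12}v$, so it projects diffeomorphically onto
$\{x>0\}\subset\bR^n$. \qed

\subsection{Proof of Proposition \ref{p:return}}\label{ss:return-pf}
Along an arc of $F_i$, set
\[
E = \rho + i\rho^3 - \eta+\eta^3.
\]
On $\Sigma$ this equals $\eta^3-\eta$ for both values of $i$. So $E$ does
not jump when we switch fields, and $E=20e$ near the origin of $\Sigma$.
Equations \eqref{e:F} give
\begin{equation}\label{e:slow}
\begin{aligned}
\dot\eta &= E_\rho - 6x\eta, &
\dot E &= -x\,(6\eta E_\eta + 14\rho E_\rho),\\
\dot\rho &= -E_\eta - 14x\rho, \qquad &
\dot\zeta_j &= x\,(\rho E_\rho - E - d_j\zeta_j).
\end{aligned}
\end{equation}
On the invariant hyperplane $x=0$, therefore, $E$ and $\zeta$ are constant,
and $(\eta,\rho)$ follows the Hamiltonian flow of $E$.

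We first take $x=E=\zeta=0$. The orbit of $F_0$ is the graph
$\rho=\eta-\eta^3$, traversed with $\dot\eta=1$. The orbit of $F_1$ is the
graph $\rho=g(\eta)$, where $g$ is the odd analytic function defined by
\[
g+g^3=\eta-\eta^3,
\]
traversed with $\dot\eta=1+3g^2$. Both orbits meet $\Sigma$ exactly at
$\eta=-1,0,1$. They do so transversally, since $\dot\rho=1-3\eta^2$. Define
two loops based at the origin:
\begin{itemize}
\item[$\Gamma_+$:] follow $F_1$ forwards from $\eta=0$ to $\eta=1$, then
  $F_0$ backwards to $\eta=0$;
\item[$\Gamma_-$:] follow $F_0$ backwards from $\eta=0$ to $\eta=-1$, then
  $F_1$ forwards to $\eta=0$.
\end{itemize}
By transversality and the implicit function theorem, the same itineraries
can be followed from every point of a small neighborhood $\Sigma'$ of the
origin in $\Sigma$. The times of arrival on $\Sigma$ depend analytically on
the initial point. This defines $R_\pm$ and, after shrinking $\Sigma'$,
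proves (i).

If the initial point has $x=0$, then $E$ and $\zeta$ are conserved, so
$R_\pm$ fixes it. Its itinerary projects to a closed loop $\Gamma_\pm(e)$ in
the $(\eta,\rho)$-plane, which depends only on $e$. Let $\tau$ denote the
time of the vector fields, counted negatively along backward arcs, and put
\[
T_\pm(e) = -\oint_{\Gamma_\pm(e)} d\tau, \qquad
A_\pm(e) = \oint_{\Gamma_\pm(e)} \rho\,d\eta.
\]
Since $g$ is odd and is positive on $(0,1)$, we get $T_\pm(0)=T_0$ and
$A_\pm(0)=\mp a$, where
\[
T_0 = \int_0^1\Bigl(1-\frac{1}{1+3g^2}\Bigr)d\eta > 0, \qquad
a = \int_0^1 g^3\,d\eta > 0.
\]
By Hamilton's equations, along $\Gamma_\pm(e)$ we also have
\begin{equation}\label{e:virial}
\oint \rho E_\rho\,d\tau = \oint \rho\,d\eta = A_\pm(e), \qquad
\oint \eta E_\eta\,d\tau = -\oint\eta\,d\rho = A_\pm(e).
\end{equation}

Now start from a general point $(x,e,Y) \in \Sigma'$. Its itinerary and
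arrival times differ by $O(x)$ from those of $(0,e,Y)$, and its first
coordinate remains $x+O(x^2)$. Integrating $\dot x=x^2$ and \eqref{e:slow},
and using \eqref{e:virial}, we obtain
\begin{align*}
x'-x &= -x^2T_\pm + O(x^3),\\
E'-E &= -20\,xA_\pm + O(x^2),\\
\zeta_j'-\zeta_j &= xA_\pm + xT_\pm\,(E+d_j\zeta_j) + O(x^2).
\end{align*}
The first two lines give the first two lines of \eqref{e:return}. In the
increment of $Y_j = \zeta_j+E/20$, the terms $xA_\pm$ cancel. Since
$E+d_j\zeta_j = d_jY_j + c_je$, this gives the third line. \qed
\begin{remark}
  The tools used in this section are classical. Formula \eqref{e:return}
  is first-order averaging for a Hamiltonian system with slowly varying
  parameters \cite{AKN}. The proof of Corollary \ref{c:trap} combines pole
  placement \cite{Son} with a sliding mode feedback \cite{Utk}. Extremals
  with infinitely many switches in finite time are familiar from the theory
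  of chattering \cite{ZB}.
\end{remark}

\section{Polynomial distributions of corank one}\label{s:one}
\subsection{Main result}
Let $(w_0,w_1,w_2)$ be coordinates on $\bC^3$, and set
\[
f = w_0w_1(w_1^2-w_0^2), \qquad t = w_1/w_0, \qquad q = w_2/w_0,
\qquad p = f^4.
\]
From now on $i=\sqrt{-1}$. Let $\xi = 2+i$, and fix $\alpha\in\bC$ with
$e^{2\pi i\alpha} = \xi$. Define
\begin{equation}\label{e:Lambda}
\Lambda = p\,dq - H\,dt, \qquad
H = \frac{\alpha pq}{t} + \frac{p}{t-1} + \frac{p^2}{t+1}.
\end{equation}
Each of the forms $dq$, $q\,dt/t$, and $dt/(t\pm1)$ becomes polynomial in
$w$ after multiplication by $f^2$. So $\Lambda$ is $f^2$ times a polynomial
one-form on $\bC^3$. In particular, both $\Lambda$ and $d\Lambda$ vanish at
every point of the cone $\{f=0\}$.

Off this cone, $(w_0,t,q)$ are coordinates and $p = w_0^{16}(t^3-t)^4$.
Hence
\begin{equation}\label{e:cover}
(t,q,p): \{f \neq 0\} \to
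(\bC\setminus\{0,\pm1\})\times\bC\times\bC^\times
\end{equation}
is a covering map of degree sixteen. It follows that $d\Lambda$ is not
identically zero. By \S \ref{ss:corank}, the form $\lambda=\re\Lambda$
defines a polynomial distribution $\ker(dz-\lambda)$ of corank one on
$\bC^3\times\bR=\bR^7$. Theorem \ref{t:main2} follows from
\begin{theorem}\label{t:one}
  For this distribution, any two points of $\bR^7$ are joined by a
  characteristic path.
\end{theorem}

\subsection{Monodromy}
By \eqref{e:char1} and Example \ref{ex:ham}, a Lipschitz path in
$\{f\neq0\}\times\bR$ is characteristic if it satisfies
\begin{equation}\label{e:fuchs}
dp = -\frac{\alpha p}{t}\,dt, \qquad
dq = \Bigl(\frac{\alpha q}{t} + \frac{1}{t-1} + \frac{2p}{t+1}\Bigr)dt,
\qquad dz = \re\frac{p^2\,dt}{t+1}.
\end{equation}
The equations for $(q,p)$ are affine linear. So they can be solved along
every piecewise smooth path in $\bC\setminus\{0,\pm1\}$, and they preserve
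the condition $p\neq0$. Solutions with $p \neq 0$ lift through
\eqref{e:cover} to characteristic paths.

For $j \in \{0,1,-1\}$, take the loop which runs straight from $t=i$ to a
point near $j$, goes once counterclockwise around a small circle centered
at $j$, and returns the same way. Let $g_j$ be the resulting transformation
of the fiber $\{(q,p,z)\} = \bC\times\bC^\times\times\bR$ over $t=i$.
\begin{lemma}\label{l:monodromy}
  There are constants $\beta,\kappa\in\bC^\times$ and $b_1,b_2,b_3\in\bC$
  such that
\begin{align*}
g_1(q,p,z) &= (q+\beta,\ p,\ z),\\
g_{-1}(q,p,z) &= (q+2\kappa p,\ p,\ z+\re(\kappa p^2)),\\
g_0(q,p,z) &= (\xi q+b_1+b_2p,\ \xi^{-1}p,\ z+\re(b_3p^2)).
\end{align*}
  The conjugates $g_{\pm1}' := g_0g_{\pm1}g_0^{-1}$ are given by the same
  formulas as $g_{\pm1}$, with $\beta$ replaced by $\xi\beta$ and $\kappa$
  by $\xi^2\kappa$.
\end{lemma}
\begin{proof}
  Continue a branch of $t^\alpha$ along the loop, and put $Q=t^{-\alpha}q$
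  and $P=t^\alpha p$. Then \eqref{e:fuchs} reads
\[
dP=0, \qquad
dQ = \frac{t^{-\alpha}\,dt}{t-1} + 2P\,\frac{t^{-2\alpha}\,dt}{t+1}, \qquad
dz = \re\Bigl(P^2\,\frac{t^{-2\alpha}\,dt}{t+1}\Bigr).
\]
  Around $\pm1$ the branch is unchanged, and the increments are given by
  residues. This yields the first two formulas, with
  $\beta = 2\pi i\cdot i^{\alpha}$ and
  $\kappa = 2\pi i\cdot i^{2\alpha}(-1)^{-2\alpha}$, where arguments are
  taken in $[0,\pi]$. Around $0$ the branch is multiplied by $\xi$, which
  gives the third formula. The last assertion follows by substitution.
\end{proof}
Call a point of the fiber \emph{reduced} if $|q|\leq|\beta|$ and
$|z|\leq 5|\kappa||p|^2$.
\begin{lemma}\label{l:reduce}
  Every point $(q,p,z)$ of the fiber is sent to a reduced point with the
  same $p$ by some word in the $g_j$ and their inverses. For each $C>0$,
  these words can be chosen of bounded length on the set where $|q|$, $|p|$,
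  and $|z|/|p|^2$ are at most $C$.
\end{lemma}
\begin{proof}
  Since $\xi^2 = 3+4i$ is not real, there is a constant $b>0$ such that, for
  all $p$,
\[
b\,|p|^2 \leq \max\bigl(|\re(\kappa p^2)|,\ |\re(\xi^2\kappa p^2)|\bigr)
\leq 5|\kappa||p|^2.
\]
  So a power of $g_{-1}$ or of $g_{-1}'$, with exponent at most
  $|z|/(b|p|^2)$ in absolute value, achieves $|z|\leq5|\kappa||p|^2$. It
  changes $q$ by an amount bounded in terms of $C$. Next, $g_1$ and $g_1'$
  fix $p$ and $z$, and they generate the translations of $q$ by the lattice
  $\beta\bZ[i]$. One of these translations, of word length bounded in terms
  of $C$, achieves $|q|\leq|\beta|$.
\end{proof}

\subsection{Proof of Theorem \ref{t:one}}
We first show that $(w,z)\sim(0,0)$ whenever $f(w)\neq0$. Solving
\eqref{e:fuchs} along a path to $t=i$ and applying Lemma \ref{l:reduce}, we
may assume that $(w,z)$ lies over a reduced point $(q_0,p_0,z_0)$.

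Given a reduced point $(q_N,p_N,z_N)$, apply $g_0$ and then Lemma
\ref{l:reduce} to obtain a reduced point $(q_{N+1},p_{N+1},z_{N+1})$. Then
$p_N = \xi^{-N}p_0$. By the formula for $g_0$, the quantities $|q|$, $|p|$,
and $|z|/|p|^2$ at $g_0(q_N,p_N,z_N)$ are bounded independently of $N$. So
the words used in all the steps can be taken from one finite set.

The $N$-th step is therefore a solution of \eqref{e:fuchs} over one of
finitely many loops in $\bC\setminus\{0,\pm1\}$, which we parametrize by arc
length. Along it, with constants independent of $N$,
\[
t,\ \dot t,\ q,\ \dot q,\ \dot p/p = O(1), \qquad p = O(5^{-N/2}), \qquad
\dot z = O(5^{-N}).
\]
Lift these steps one after another through \eqref{e:cover}. On our loops,
$t^3-t$ is bounded away from zero. Since $w_0^{16} = p/(t^3-t)^4$, we get
$w_0 = O(5^{-N/32})$ and $\dot w_0/w_0 = O(1)$. As $w_1=tw_0$ and
$w_2=qw_0$, both $w$ and $\dot w$ are $O(5^{-N/32})$ on the $N$-th step.
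Thus the lengths of the lifted steps are summable. Their endpoints tend to
$(0,0)$, because also $|z_N|\leq5|\kappa||p_N|^2$. Lemma \ref{l:concat} now
gives $(w,z)\sim(0,0)$.

The relation $\sim$ is invariant under translation in $z$. So for any $z$,
and any $w$ with $f(w)\neq0$, we have $(0,z)\sim(w,z)\sim(0,0)$. Finally,
suppose that $f(w)=0$. Then $\lambda$ and $d\lambda$ vanish along the segment
from $w$ to $0$, so $(w,z)\sim(0,z)$ by \eqref{e:char1}. Hence every point is
equivalent to the origin. \qed
\begin{remark}
  That branching of the leaves is the obstacle to the volume argument was
  observed in \cite{BPR1}, where a non-splittable foliation is obtained from
  a construction of Hirsch. The role of the substitution $p=f^4$ above is to
  compress infinitely many branchings, within finite length, into a
  neighborhood of a zero of a polynomial form.
\end{remark}

\section{Smooth distributions of corank one}\label{s:smooth}
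For smooth forms the choices can be put in by hand, in the spirit of
Kupka's example \cite{Kup}.

Use coordinates $(t,s,q,p)$ on $\bR^4$. Fix three nonnegative smooth
functions of integral one, supported in disjoint closed subintervals of
$(0,1)$. For $k\geq1$, transport them affinely to the interval
$(\frac1{k+1},\frac1k)$ and renormalize them to have integral one. Call the
results $a_k$, $b_k$, and $c_k$. Let $\phi$ be a smooth function equal to $0$
on $(-\infty,\frac13]$ and to $1$ on $[\frac23,\infty)$. Put
\[
H = \sum_{k\geq1} 2^{-k}\phi(k^2s)\,
\bigl(a_k(t)\,p - b_k(t)\,q - 3c_k(t)\bigr), \qquad
\lambda = p\,dq-H\,dt.
\]
On a compact set, each derivative of the $k$-th term is bounded by $2^{-k}$
times a polynomial in $k$. So $H$ is smooth. The coefficient of
$dp\wedge dq$ in $d\lambda$ is one. Hence $\Delta=\ker(dz-\lambda)$
satisfies $\Delta+[\Delta,\Delta]=T\bR^5$. Theorem \ref{t:main3} follows
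from
\begin{proposition}
  Every point $(t,s,q,p,z)$ with $t>1$, $s \in \bR$, $q,p\in[0,1]$, and
  $z\in[1,3]$ is joined to the origin by a characteristic path.
\end{proposition}
\begin{proof}
  Choose digits $\epsilon_k,\epsilon_k',\epsilon_k''\in\{0,1\}$ for
  $k\geq1$. Take a path from $(0,0)$ to $(1,0)$ in the $(t,s)$-plane, made of
  segments parallel to the axes, along which $t$ is nondecreasing. We arrange
  that it passes over the supports of $a_k$, $b_k$, and $c_k$ at the heights
  $s=\epsilon_kk^{-2}$, $\epsilon_k'k^{-2}$, and $\epsilon_k''k^{-2}$,
  respectively, and that it changes height only outside these supports. Since
  $\sum k^{-2}<\infty$, it can be chosen of finite length. Along it we have
  $H_s=0$, for all values of $q$ and $p$.

  By Example \ref{ex:ham}, this path lifts to a characteristic path from the
  origin, given by
\[
dq = \sum_k 2^{-k}\epsilon_k\, a_k\,dt, \qquad
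dp = \sum_k 2^{-k}\epsilon_k'\, b_k\,dt, \qquad
dz = q\,dp + 3\sum_k 2^{-k}\epsilon_k''\, c_k\,dt.
\]
  At its endpoint,
\[
q = \sum_k 2^{-k}\epsilon_k, \qquad p = \sum_k 2^{-k}\epsilon_k', \qquad
z = \int q\,dp + 3\sum_k2^{-k}\epsilon_k''.
\]
  Choose the $\epsilon_k$ and $\epsilon_k'$ to give the prescribed $q$ and
  $p$. The integral $\int q\,dp$ lies in $[0,1]$ and does not depend on the
  $\epsilon_k''$. So the latter can be chosen to give any $z\in[1,3]$.
  Finally, $H$ vanishes for $t\geq1$. We may therefore continue along a
  segment to any $(t,s)$ with $t>1$, keeping $(q,p,z)$ fixed.
\end{proof}
For analytic distributions, Theorems \ref{t:main1} and \ref{t:main2} and the
known positive results decide the Sard conjecture for all pairs $(m,n)$ but
two.
\begin{question}
  Does the Sard conjecture hold for analytic distributions of corank one in
  dimensions five and six?
\end{question}

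\end{document}
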